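\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{hyperref}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathds1}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\cc}{\mathfrak c}
\newcommand{\fr}{\mathrm f}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
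\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}
\newcommand{\substep}[1]{\medskip\noindent\textit{Substep} #1.}

\title[Acoustic eigenstates and the mean free path]{Spreading of low-energy acoustic eigenstates up to and beyond the mean free path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the localization length of the acoustic operator $-\nabla\cdot A\nabla$ at low energy $\lambda$, for random coefficients with finite range of dependence and arbitrary contrast. Every eigenstate spreads over distances $\lambda^{\e-1}$ in dimension $d=1$, where the exponent is optimal, and over distances $\lambda^{\e-\frac{d+1}2-\frac d{40}}$ in dimension $d\ge2$, which exceeds the Rayleigh mean free path by a power. The previous bound was $\lambda^{\e-\frac{d+2}4}$. The proof renormalizes the operator into a weakly disordered one, and compares the latter with a model from free probability. We also show that, under the same assumptions, eigenvalues can accumulate at zero in dimension three.
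\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{General overview}
Let $A$ be a random field of symmetric $d\times d$ matrices on $\R^d$ such that
\begin{equation}\label{eq:ell}
\tfrac1{C_0}\Id\le A\le\Id
\end{equation}
for some constant $C_0$. We call $A$ \emph{admissible} if, in addition, its law is invariant under translations by $\Z^d$, and its restrictions to any two sets are independent once their distance exceeds some fixed constant. We study the operator
\[H:=-\nabla\cdot A\nabla\qquad\text{on }\Ld^2(\R^d)\]
at energies $\lambda\downarrow0$. A wave of energy $\lambda$ averages the medium over its wavelength $\lambda^{-1/2}$, so it feels a disorder of relative size $\lambda^{d/4}$ only. It should therefore be scattered after the Rayleigh mean free path $\lambda^{-(d+1)/2}$. Physicists predict that the localization length is of this order for $d=1$, is exponentially large in $1/\lambda$ for $d=2$, and is infinite for $d\ge3$~\cite{JSS}. Rigorous results are of two kinds:
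\begin{enumerate}[---]
\item Localization has been proved for a one-dimensional model~\cite{SS}, and near spectral edges other than $0$~\cite{FK}. For the discrete one-dimensional operator, the Lyapunov exponent is known to vanish linearly in $\lambda$, see~\cite{LWZ}.
\smallskip\item In any dimension, Duerinckx and Gloria~\cite[Theorem~1.1(iii)]{DG} used long-time homogenization of the wave equation to show that eigenstates have width at least $\lambda^{\e-(d+2)/4}$. This is the geometric mean of the wavelength and the mean free path. To our knowledge, it is the best bound so far.
\end{enumerate}
Here we reach the mean free path in all dimensions, and go beyond it for $d\ge2$.

\subsection{Main result: spreading of eigenstates}
As in~\cite{DG}, the width of a function is measured from the origin: for $0<\theta<\frac12$,
\[\ell_\theta(\psi):=\inf\big\{r\ge0:\|\psi\|_{\Ld^2(B_r)}\ge(1-\theta)\|\psi\|_{\Ld^2(\R^d)}\big\}.\]

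\begin{theor}\label{th:main}
Let $A$ be admissible, and set
\[\beta_1:=1,\qquad\beta_d:=\frac{d+1}2+\frac d{40}\quad\text{for }d\ge2.\]
For all $\e>0$, there are $c>0$ and a positive random variable $\lambda_\e$ with $\E[\exp(\lambda_\e^{-c})]<\infty$ such that the following holds almost surely. Every eigenstate $\psi_\lambda$ of $H$ with eigenvalue $\lambda\le\lambda_\e$ satisfies
\[\|\psi_\lambda\|_{\Ld^2(B_R)}\le\lambda^c\|\psi_\lambda\|_{\Ld^2(\R^d)}\qquad\text{for }R=\lambda^{\e-\beta_d},\]
and
\[\ell_\theta(\psi_\lambda)\ge\lambda^{\e-\beta_d}\qquad\text{for all }0<\theta<\tfrac12.\]
\end{theor}

\begin{rem}[Energy distribution]
For $\e\le\frac12$, Caccioppoli's inequality gives $\lambda^{-1/2}\|\nabla\psi_\lambda\|_{\Ld^2(B_{R/2})}\lesssim\|\psi_\lambda\|_{\Ld^2(B_R)}$. The energy density thus spreads as far as the mass does.
\end{rem}

The next result limits what can be true for all admissible fields.

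\begin{theor}\label{th:upper}$ $
\begin{enumerate}[(i)]
\item For $d=1$, there is an admissible field for which, almost surely, $H$ has eigenstates $\psi_\lambda$ along a sequence $\lambda\downarrow0$ with
$\ell_\theta(\psi_\lambda)\le C_\theta\lambda^{-1}|\!\log\lambda|$ for all $0<\theta<\frac12$.
\smallskip\item For $d=3$, there is an admissible field for which, almost surely, $H$ has compactly supported eigenstates $\psi_\lambda$ along a sequence $\lambda\downarrow0$, with
$\ell_\theta(\psi_\lambda)\le\exp(C\lambda^{-3/2}|\!\log\lambda|)$.
\end{enumerate}
\end{theor}

Some comments are in order.
\begin{enumerate}[---]
\item {\it Comparison with~\cite{DG}:}\\
Admissible fields include the finite-range fields of~\cite{DG}, as well as random checkerboards. For $d=1,2,3$, the exponents $0.75$, $1$, $1.25$ become $1$, $1.55$, $2.075$. For $d=1$, the exponent $1$ was obtained in~\cite{DG} for a particular hyperuniform model; it is optimal for admissible fields by Theorem~\ref{th:upper}(i). We do not treat the quasiperiodic and Gaussian fields that are also considered in~\cite{DG}.
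\smallskip\item {\it Comparison with Schr\"odinger operators:}\\
For small random potentials, spreading up to the mean free path is proved in~\cite{SSW,Chen,BDH1}. Diffusion beyond that scale is established in~\cite{ESY,BDH2}, and~\cite{BDH2} deduces a power gain on the localization length for most eigenfunctions of the Gaussian Anderson model. Two recent preprints~\cite{OAI} claim to determine the spectral type of the lattice Anderson model with independent uniform potentials, at weak disorder for $d\ge3$ and at any disorder for $d=2$. None of these works applies to our setting, where the disorder is not small, sits in the principal part, and need not be a function of independent variables.
\smallskip\item {\it What remains open:}\\
For $d\ge2$, Theorem~\ref{th:main} falls far short of the physical predictions, and the number $\frac1{40}$ is an artifact of the proof. We have not been able to prove a superpolynomial bound. Theorem~\ref{th:upper}(ii) shows that the predicted absence of low eigenvalues for $d=3$ is false for general admissible fields. However, the example is not smooth and is only $\Z^3$-stationary, and the prediction is open for smooth coefficients.
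\end{enumerate}

\subsection{General strategy: renormalization and freeness}
We first eliminate all scales below the wavelength by an exact identity, in the manner of the smooth Feshbach map~\cite{BCFS}. This leaves a constant-coefficient operator plus a centered, short-range random perturbation of size $g\approx\lambda^{d/4}$. To obtain this size, we expand around a constant medium, as in~\cite{Bou18}, and split the Green's function into pieces of finite range, as in~\cite{BGM}. We then improve a small homogenization exponent up to the central limit exponent, in the spirit of~\cite{AKM}. No higher-order corrector is needed.

In units of the wavelength, the mean free path is $g^{-2}$. Below that scale, the Born series converges in norm. This idea goes back to~\cite{SSW,Bou02}, and we follow~\cite{BDH1} in deriving it from the noncommutative Khintchine inequality.

Beyond that scale, we use the theory of intrinsic freeness~\cite{BBvH,BvH} to replace the perturbation by a semicircular operator. This works for $d\ge2$ because the energy surface is curved. Since the comparison is at the level of spectra, it excludes every localized eigenstate, and not only most of them. The semicircular model factorizes on Fock space, as in~\cite{Leh}, and we analyze it with a Lyapunov function built from a linear Boltzmann equation. The scattering cross section is unknown and may vanish, so our estimates only use an upper bound on it.

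\subsection*{Notation}
\begin{enumerate}[---]
\item Constants $C,c>0$, and those implicit in $\lesssim$ and $\simeq$, may depend on the law of $A$ and on exponents such as $\e$, but never on $\lambda$ or $g$. The symbols $\lessapprox$ and $O^*(\cdot)$ allow an extra factor $|\!\log g|^C$.
\item $B_r$ is the ball of radius $r$ around $0$, and $\langle\xi\rangle:=(1+|\xi|^2)^{1/2}$. Norms without subscript are Hilbert space norms or operator norms, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.
\item We write $D:=-i\nabla$ and $\nabla^*:=-\nabla\cdot$, and we often identify a function $F(\xi)$ with the multiplier $F(D)$.
\item We fix a radial function $0\le\zeta\in C_c^\infty(B_{1/4})$ with integral $1$, and set $J:=\hat\zeta(D)$.
\end{enumerate}

\subsection{Large-scale quasimode estimates}
Theorem~\ref{th:main} follows from an estimate that is meaningful whatever the spectral type.

\begin{theor}\label{th:quasi}
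Let $A$ be admissible. For all $\e>0$, there are $c>0$ and a positive random variable $\lambda_\e$ with $\E[\exp(\lambda_\e^{-c})]<\infty$ such that, almost surely, for all $0<\lambda\le\lambda_\e$ and all $\psi$ in the domain of $H$,
\[\|\psi\|_{\Ld^2(B_R)}\le\lambda^c\Big(\|\psi\|+\lambda^{\frac d2-2\beta_d}\|(H-\lambda)\psi\|\Big),\qquad R=\lambda^{\e-\beta_d}.\]
\end{theor}

For the wave equation, the energy window $\lambda^{2\beta_d-d/2}$ corresponds to a time that equals $\lambda^{-2\beta_d}$ divided by the mean free path. This is the diffusive relation between time and distance. We do not prove convergence to a diffusion.

\subsection*{Structure of the article}
Section~\ref{sec:primer} collects the tools that we import. Section~\ref{sec:red} reduces $H$ to a weakly disordered model, which is analyzed in Section~\ref{sec:weak}. The three theorems are proved in Section~\ref{sec:th}.

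\section{A primer on correctors and free models}\label{sec:primer}

From homogenization theory, we only need a suboptimal bound on first-order correctors.

\begin{lem}[Correctors; {\cite[Chapters~4 and~6]{AKM}}, see also~\cite{GO}]\label{lem:cor}
Let $A$ be admissible. There are a constant symmetric matrix $\bar A$ with the same ellipticity bounds as $A$, scalar fields $\phi_i$, and skew-symmetric matrix fields $\sigma_i$, all with stationary square-integrable gradients, such that
\[A(e_i+\nabla\phi_i)=\bar Ae_i+\nabla\cdot\sigma_i,\qquad1\le i\le d,\]
and, for all cubes $Q$ of side $r\ge1$ and all $p\ge2$,
\[\Big\|\Big(\fint_Q\Big|(\phi,\sigma)-\fint_Q(\phi,\sigma)\Big|^2\Big)^{\frac12}\Big\|_{\Ld^p(\Pm)}\le Cp^Cr^{\frac34}.\]
\end{lem}

For $d=1$ this is elementary, as $\sigma=0$ and $\phi'=\bar A/A-1$. The next statement is the noncommutative Khintchine inequality, combined with symmetrization.

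\begin{lem}[{\cite[Section~9.8]{Pis}}]\label{lem:nck}
Let $X_i$ be finitely many independent, centered, self-adjoint Hilbert--Schmidt operators with $X_i^2\le Y_i$ for some deterministic $Y_i$. Then, for $p\ge2$,
\[\E\Big[\Big\|\sum_iX_i\Big\|^p\Big]\le(C\sqrt p)^p\Tr\Big[\Big(\sum_iY_i\Big)^{p/2}\Big].\]
\end{lem}

We turn to free models. Let $(\mathsf e_j)_j$ be an orthonormal basis of the centered real square-integrable functions of $A$. Let $l_j$ be the creation operators on the full Fock space $\mathcal F$, so that $l_i^*l_j=\delta_{ij}$. For a uniformly bounded, centered, self-adjoint random operator $X$ on a Hilbert space $\mathcal H$, define on $\mathcal H\otimes\mathcal F$
\[\cc(X):=\sum_j\E[\mathsf e_jX]\otimes l_j,\qquad X^\fr:=\cc(X)+\cc(X)^*.\]
We identify a deterministic operator $O$ with $O\otimes1$. The map $X\mapsto X^\fr$ is linear, and Parseval's identity gives
\begin{equation}\label{eq:fock}
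\cc(X)^*O\,\cc(X)=\E[XOX],\qquad\|X^\fr\|\le2\sigma(X),\qquad\text{where }\sigma(X):=\|\E[X^2]\|^{\frac12}.
\end{equation}
For matrices, $X^\fr$ is the free model of~\cite{BBvH}. If $X=\sum_iX_i$ is a finite sum of independent, centered, self-adjoint terms, we also set
\begin{gather*}
v(X):=\sup_{\|O\|_\HS\le1}\E\big[|\Tr OX|^2\big]^{\frac12},\qquad\varrho(X):=\operatorname*{ess\,sup}\max_i\|X_i\|,\\
\mathcal E_t(X):=(v\sigma)^{\frac12}t^{\frac34}+vt^{\frac12}+(\varrho\sigma^2t^2)^{\frac13}+\varrho t.
\end{gather*}

\begin{lem}[Intrinsic freeness; {\cite[Theorem~2.10]{BBvH}, \cite[Theorem~2.6]{BvH}}]\label{lem:free}
Let $X$ be such a sum of $n\times n$ matrices, and let $Z$ be deterministic and self-adjoint. For $t\ge\log n$, with probability at least $1-2ne^{-t}$, the spectrum of $Z+X$ lies within distance $C\mathcal E_t(X)$ of the spectrum of $Z+X^\fr$. The constant $C$ is universal.
\end{lem}

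\begin{cor}\label{cor:free}
Let $X$ be such a sum, with all terms taking values in a fixed $n$-dimensional subspace $\mathcal H_0\subset\mathcal H$. Let $Z,Y$ be deterministic bounded operators with $\|Y\|\le1$, and assume that $\|(Z+X^\fr Y)^{-1}\|\le k$. Set $n':=Cn(1+k\|Z\|)$. If $t\ge\log n'$ and $\mathcal E_t(X)\le\frac1{Ck}$, then $\|(Z+XY)^{-1}\|\le2k$ with probability at least $1-2n'e^{-t}$.
\end{cor}

\begin{proof}
Consider the self-adjoint operators
\[\mathbf Z:=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix},\qquad\mathbf X:=\begin{pmatrix}0&XY\\Y^*X&0\end{pmatrix}.\]
Then $\mathcal E_t(\mathbf X)\lesssim\mathcal E_t(X)$, and $\mathbf Z+\mathbf X^\fr$ has no spectrum in $(-\frac1k,\frac1k)$. Let $\mathbf Z'$ be obtained from $\mathbf Z$ by rounding its spectrum to multiples of $\frac1{8k}$. The images of $\mathcal H_0\oplus Y^*\mathcal H_0$ under the spectral projections of $\mathbf Z'$ span a space of dimension at most $n'$. This space reduces $\mathbf Z'$ and $\mathbf X$, and both $\mathbf X$ and $\mathbf X^\fr$ vanish on its orthogonal complement. Applying Lemma~\ref{lem:free} on it, we find that $\mathbf Z+\mathbf X$ has no spectrum in $(-\frac1{2k},\frac1{2k})$ with the stated probability.
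\end{proof}

\section{Proof of the reduction to weak disorder}\label{sec:red}

Multiplying $A$ by $\frac12$ and changing $C_0$, we assume in this section that $\frac1{C_0}\le A\le\frac12$. We fix a small constant $\nu>0$ and set $r_\lambda:=(\nu/\lambda)^{1/2}$.

For a kernel $W$ and a set $E\subset\R^d$, let $W_E(x,y):=\one_E(\frac{x+y}2)W(x,y)$. A family of pairs $(h,W)$, indexed by a small parameter $g$, is called a \emph{weakly disordered model} if the following hold with some $r_0\simeq|\!\log g|$.
\begin{enumerate}[(H1)]
\item $h$ is a deterministic real symbol, and $h-h_0\to0$ in $C^k_b(\R^d)$ for all $k$ as $g\downarrow0$. Here $h_0(\xi)=a(\xi)(\xi\cdot\bar A\xi-\nu)$, with $a\simeq1$ smooth and $h_0-|\xi|^2\in C_b^\infty(\R^d)$.
\item $W$ is a real, symmetric, centered random kernel with $|W(x,y)|\le g\one_{|x-y|\le r_0}$. The kernels $W_E$ and $W_{E'}$ are independent if $\dist(E,E')\ge r_0$.
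\item The law of $W$ is invariant under the shifts $W\mapsto W(\cdot+z,\cdot+z)$ by a lattice $\tau\Z^d$, with $0<\tau\le g^{2/d}$.
\end{enumerate}
To such a model we associate the operator
\[K:=h(D)+JW_QJ,\qquad Q:=[-g^{-4},g^{-4}]^d.\]
We also fix a cut-off $\chi:=\chi^\circ(g^4\cdot)$, where $\chi^\circ\in C_c^\infty(B_{1/2})$ takes values in $[0,1]$ and equals $1$ on $B_{1/4}$. Since $h-|\xi|^2$ is Lipschitz and $W$ has short range, we have
\begin{equation}\label{eq:comm}
JW_QJ\chi=JWJ\chi,\qquad\|[h(D),\chi]u\|\lesssim g^4\|u\|_{H^1},\qquad\|[JW_QJ,\chi]\|\lesssim g^4.
\end{equation}

\begin{prop}\label{prop:red}
Let $0<\alpha<\frac d2$ and $g:=r_\lambda^{-\alpha}$. There is a weakly disordered model such that the following holds with probability at least $1-C\exp(-g^{-1/C})$. For all $\psi\in H^1(\R^d)$ with $f:=(\nabla^*A(r_\lambda\cdot)\nabla-\nu)\psi\in\Ld^2(\R^d)$, there is $u\in H^2(\R^d)$ with
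\[\|u\|\lesssim\|\psi\|,\qquad\|Ku\|\lesssim\|f\|+g^3\|\psi\|,\qquad\|\psi\|_{\Ld^2(B_{R/2})}\lesssim\|u\|_{\Ld^2(B_R)}+\|f\|+g^3\|\psi\|,\]
for all $g^{-1}\le R\le g^{-3}$.
\end{prop}

The proof has five steps.

\step1 Elimination of the scales below $r$.\\
For $2\le r\le r_\lambda$, define
\[F_r(\xi):=\frac{\hat\zeta(r\xi)^4}{\hat\zeta(r\sqrt\lambda e_1)^4},\qquad\gamma_r(\xi):=\frac{1-F_r(\xi)}{|\xi|^2-\lambda},\qquad\Gamma_r:=\nabla\gamma_r(D)\nabla^*.\]
As $\zeta$ is radial, $\gamma_r$ is entire of exponential type $r$. By the Paley--Wiener theorem, the kernels of $\gamma_r(D)$ and $\Gamma_r$ have range at most $r$. Moreover,
\begin{equation}\label{eq:gamma}
|\gamma_r(\xi)|\lesssim r^2\langle r\xi\rangle^{-2},\qquad|\xi|^2\gamma_r=1-F_r+\lambda\gamma_r,\qquad0\le F_r\le1+C\nu,
\end{equation}
with constants independent of $\nu\ll1$. We fix $\nu\le\frac14$ so small that $\|\Gamma_r\|\le1+\frac1{2C_0}$. Set $\Bc:=\Id-A$, so that $\frac12\le\Bc\le1-\frac1{C_0}$ and $\|\Gamma_r\|\|\Bc\|\le1-\frac1{2C_0}$, and define
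\[T_r:=(\Bc^{-1}-\Gamma_r)^{-1}=\sum_{j\ge0}\Bc(\Gamma_r\Bc)^j,\qquad T_r':=\sum_{j\le n}\Bc(\Gamma_r\Bc)^j.\]
We choose $n\simeq\log r$ so that $\|T_r-T_r'\|\le r^{-2d}$. The function $T_r'f$ is supported in the $nr$-neighborhood of the support of $f$, and only depends on $A$ in that neighborhood.

Let $\bar T_r$ be the average of $\E[T_r]$ over conjugation by translations in $[0,1)^d$. It is a Fourier multiplier, and like $T_r$ it satisfies
\begin{equation}\label{eq:Tbar}
\tfrac14\le\bar T_r\le\big(1+\tfrac1{C_0}-\Gamma_r\big)^{-1}.
\end{equation}
Set $\|f\|_r:=\|\langle rD\rangle^{2d}f\|$. As $\E[T_r]$ is $\Z^d$-periodic, it defines the same form as $\bar T_r$ on functions with frequencies in $B_1$. Hence
\begin{equation}\label{eq:per}
|\langle f,(\E[T_r]-\bar T_r)f'\rangle|\lesssim r^{-2d}\|f\|_r\|f'\|_r.
\end{equation}
We shall prove, for all $\alpha<\frac d2$, that
\begin{equation}\tag{$P_\alpha$}\label{eq:P}
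\|\langle f,(T_r-\bar T_r)f'\rangle\|_{\Ld^p(\Pm)}\le Cp^Cr^{-\alpha}\|f\|_r\|f'\|_r
\end{equation}
for all deterministic $f,f'$, all $p\ge2$, and all $2\le r\le r_\lambda$. Below, $(\chi_z)_{z\in\Z^d}$ is a smooth partition of unity at scale $r$, with $\chi_z$ supported in $Q_z:=r(z+(-1,1)^d)$.

\step2 Proof of $(P_{1/4})$.\\
Let $\bar\Bc:=\Id-\bar A$ and $T_r^0:=(\bar\Bc^{-1}-\Gamma_r)^{-1}$, and set $E:=\bar\Bc^{-1}T^0_rf'$, so that $\|E\|_r\lesssim\|f'\|_r$. Let $(\phi^z,\sigma^z)$ be $(\phi,\sigma)$ minus its average on $Q_z$, and define
\[\Phi:=\sum_{z,i}\phi_i^z\chi_zE_i,\qquad\Psi:=\sum_{z,i}\sigma_i^z\chi_zE_i,\qquad\mathcal R:=\sum_{z,i}(A\phi_i^z-\sigma_i^z)\nabla(\chi_zE_i).\]
By Lemma~\ref{lem:cor}, Minkowski's inequality, and Sobolev's inequality on each $Q_z$, the quantity $\mathcal X:=r^{-1}\|(\Phi,\Psi)\|+\|\mathcal R\|$ satisfies $\|\mathcal X\|_{\Ld^p(\Pm)}\le Cp^Cr^{-1/4}\|f'\|_r$. The corrector equation gives
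\[Y:=\Bc(E+\nabla\Phi)=T_r^0f'+\nabla\Phi-\nabla\cdot\Psi-\mathcal R,\]
so $|\langle f,Y-T^0_rf'\rangle|\lesssim\|f\|_r\mathcal X$. Since $\nabla\cdot\Psi$ is divergence-free, it is annihilated by $\Gamma_r$, and
\[(\Bc^{-1}-\Gamma_r)Y=f'+(1-\Gamma_r)\nabla\Phi+\Gamma_r\mathcal R.\]
By~\eqref{eq:gamma}, the symbol of $(1-\Gamma_r)\nabla$ is $i\xi(F_r-\lambda\gamma_r)=O(r^{-1})$. Hence $\|Y-T_rf'\|\lesssim\mathcal X$. This proves $(P_{1/4})$ with $T^0_r$ in place of $\bar T_r$. Averaging over the law and over translations, we deduce
\begin{equation}\label{eq:mean}
|\bar T_r(\xi)-T_r^0(\xi)|\lesssim r^{-\frac14}\langle r\xi\rangle^{4d},
\end{equation}
and $(P_{1/4})$ follows.

\step3 Improvement of the exponent.\\
Assume~\eqref{eq:P} for some $0<\alpha<\frac d2$. Set $X:=T_r-\bar T_r$ and $X':=T_r'-\E[T'_r]$. By~\eqref{eq:per}, $X-X'$ satisfies the bound in~\eqref{eq:per}, so $X'$ also satisfies~\eqref{eq:P}. Let $\tilde\chi_z$ be the sum of the $\chi_{z'}$ over $|z'-z|\le Cn$. The variables
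\[\langle\chi_zf,X'f'\rangle=\langle\chi_zf,X'\tilde\chi_zf'\rangle,\qquad z\in\Z^d,\]
are centered and split into $Cn^d$ families of independent variables. As $\sum_z\|\tilde\chi_zf'\|_r^2\lesssim n^d\|f'\|_r^2$, the Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{eq:lin}
\|\langle f,Xf'\rangle\|_{\Ld^p(\Pm)}\le C(np)^C\Big(r^{-\alpha}\sup_z\|\chi_zf\|_r+r^{-2d}\|f\|_r\Big)\|f'\|_r.
\end{equation}
Next, let $e_{z,m}:=r^{-d/2}\chi_ze^{im\cdot x/r}$ for $m\in\Z^d$, so that $\|e_{z,m}\|_r\lesssim\langle m\rangle^{2d}$. Local Fourier series give $\|\langle rD\rangle^{-3d}w\|^2\lesssim\sum_{z,m}\langle m\rangle^{-6d}|\langle e_{z,m},w\rangle|^2$. We apply this to $w=X'f$, replace $f$ by $\tilde\chi_zf$ in each term, and use Minkowski's inequality. We get
\begin{equation}\label{eq:quad}
\big\|\|\langle rD\rangle^{-3d}Xf\|\big\|_{\Ld^p(\Pm)}\le C(np)^Cr^{-\alpha}\|f\|_r.
\end{equation}

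Now let $r':=r^{1+2\alpha/d}\le r_\lambda$, and set
\[\Gamma':=\Gamma_{r'}-\Gamma_r,\qquad\tilde T:=(\bar T_r^{-1}-\Gamma')^{-1},\qquad\Xi:=1+\Gamma'\tilde T.\]
By~\eqref{eq:Tbar}, $\bar T_r^{-1}-\Gamma'\ge\frac1{2C_0}$, so $\tilde T$ and $\Xi$ are bounded multipliers. Since $T_{r'}=(T_r^{-1}-\Gamma')^{-1}$, the resolvent identity yields $T_{r'}-\tilde T=\Xi^*X(1+\Gamma'T_{r'})$. Inserting the adjoint of this identity into its right-hand side, we obtain
\begin{equation}\label{eq:RG}
T_{r'}-\tilde T=\Xi^*X\Xi+\Xi^*X(\Gamma'+\Gamma'T_{r'}\Gamma')X\Xi.
\end{equation}
We test this with $f,f'$ such that $\|f\|_{r'}=\|f'\|_{r'}=1$. Sobolev's inequality gives $\|\chi_z\Xi f\|_r\lesssim(r/r')^{d/2}=r^{-\alpha}$. By~\eqref{eq:lin}, the first term thus has $\Ld^p(\Pm)$ norm at most $C(np)^Cr^{-2\alpha}$. The symbol of $\Gamma'$ is bounded and equals $\xi\otimes\xi\,(F_r-F_{r'})/(|\xi|^2-\lambda)$, so it is $O(\langle r\xi\rangle^{-6d})$. By~\eqref{eq:quad}, the second term obeys the same bound as the first. Averaging gives this bound for $\bar T_{r'}-\tilde T$ as well.

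As~\eqref{eq:P} is trivial on bounded scales, it therefore holds for all exponents below $2\alpha d/(d+2\alpha)$. The iterates of this map converge to $\frac d2$, and the claim of Step~1 follows.

\step4 The effective model.\\
We take $r=r_\lambda$, rescale space by $r_\lambda$, and drop the index $r$. The energy becomes $\nu$, and $\gamma,F$ become fixed symbols. Let $P:=F(D)^{1/2}=c_\nu J^2$, with $c_\nu:=\hat\zeta(\sqrt\nu e_1)^{-2}$, and define
\[K^\circ:=-\triangle-\nu-P\nabla^*T\nabla P,\qquad h(\xi):=|\xi|^2-\nu-F(\xi)\,\xi\cdot\bar T(\xi)\xi.\]
The $j$th term of the series for $\bar T$ has range $j$ and exponentially small norm. By Bernstein's inequality, $\bar T(\xi)$ is bounded in every $C^k_b$, uniformly in $\lambda$. With~\eqref{eq:mean} and interpolation, we deduce $h-h_0\to0$ in every $C_b^k$, where $h_0$ is defined like $h$ with $T^0$ in place of $\bar T$. Writing $\beta:=\xi\cdot\bar\Bc\xi$, we have $\xi\cdot T^0\xi=\beta/(1-\gamma\beta)$ and $|\gamma\beta|\le1-\frac1{2C_0}$. Hence
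\[h_0=|\xi|^2-\nu-\frac{F\beta}{1-\gamma\beta}=\frac{\xi\cdot\bar A\xi-\nu}{1-\gamma\beta},\]
which proves~(H1). Since $r_\lambda^{-2d}\le g^4$, the bound~\eqref{eq:per} gives, in operator norm,
\begin{equation}\label{eq:K0}
K^\circ=h(D)+JW^\circ J+O(g^4),
\end{equation}
where
\[W^\circ(x,y):=-c_\nu^2\big\langle\nabla\zeta(\cdot-x),(T'-\E[T'])\nabla\zeta(\cdot-y)\big\rangle.\]
This kernel is bounded, real, symmetric and centered. Its range and its range of dependence are $O(|\!\log g|)$. By $(P_{\alpha'})$ with $\alpha<\alpha'<\frac d2$, we have $\Pm[|W^\circ(x,y)|>\frac g2]\le C\exp(-g^{-1/C})$. The kernel
\[W:=W^\circ\one_{|W^\circ|\le g/2}-\E\big[W^\circ\one_{|W^\circ|\le g/2}\big]\]
satisfies (H2), and (H3) with $\tau=r_\lambda^{-1}$. By Markov's inequality, the event $\|W_Q-W^\circ_Q\|_\HS\le g^4$ has probability at least $1-C\exp(-g^{-1/C})$.

\step5 Conclusion.\\
Let $\psi,f$ be as in the statement, and set $u_0:=P\psi$. The equation reads
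\begin{equation}\label{eq:psi}
(-\triangle-\nu)\psi=f+\nabla^*\Bc\nabla\psi.
\end{equation}
Applying $\gamma(D)$ gives $\psi=Pu_0+\gamma f+\gamma\nabla^*\Bc\nabla\psi$. Taking the gradient and solving for $\Bc\nabla\psi$, we find $\Bc\nabla\psi=T\nabla(Pu_0+\gamma f)$. We insert this in the previous identity, and in~\eqref{eq:psi} after applying $P$:
\[\psi=(1+\gamma\nabla^*T\nabla)(Pu_0+\gamma f),\qquad K^\circ u_0=Pf+P\nabla^*T\nabla\gamma f.\]
The operators $\nabla\gamma$ and $\nabla P$ are bounded and have range at most $1$. Set $u:=\chi u_0$. Replacing $T$ by $T'$ in the first identity gives the bound on $\|\psi\|_{\Ld^2(B_{R/2})}$. The second identity gives $\|K^\circ u_0\|\lesssim\|f\|$. Note that~\eqref{eq:comm} also holds for $W^\circ$, up to a logarithmic factor, and that $\|u_0\|_{H^1}\lesssim\|\psi\|$. On the event of Step~4, \eqref{eq:K0} thus yields $\|Ku\|\lesssim\|f\|+g^3\|\psi\|$.\qed

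\section{Proof of the weak-disorder estimate}\label{sec:weak}

\begin{prop}\label{prop:weak}
Let $\kappa_1:=2$ and $\kappa_d:=\frac{21}{10}$ for $d\ge2$. Let $0<\e\le\frac1{25}$ and $R:=g^{3\e/2-\kappa_d}$. Consider a weakly disordered model with $g$ small enough. With probability at least $1-\exp(-\frac12g^{-\e/4})$, we have for all $u\in H^2(\R^d)$,
\[\|u\|_{\Ld^2(B_R)}\le g^{\e/5}\big(\|u\|+g^{2-2\kappa_d}\|Ku\|\big).\]
\end{prop}

Throughout the proof, we set
\[\delta:=g^{2-\e},\qquad t:=g^{-\e/4},\qquad\rho:=(1+|h|/\delta)^{\frac12},\qquad\Theta:=\hat\zeta/\rho,\qquad X:=\Theta W_Q\Theta,\]
so that $\rho^{-1}K\rho^{-1}=h/\rho^2+X$. We write $K^\fr:=h+(JW_QJ)^\fr$. For $d\ge2$, we also use
\[\eta:=g^{\frac{11}5-\e},\qquad N:=g^2/\eta=g^{\e-\frac15},\qquad q_0:=g^{\frac25},\]
and we note that
\begin{equation}\label{eq:param}
R\sqrt N=g^\e/\eta,\qquad Rg^2=g^\e\sqrt N\ge1,\qquad N^{-\frac14}\le g^\e.
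\end{equation}
We split the proof into six steps. The case $d=1$ only needs the first two.

\step1 Geometry of the energy surface $S:=\{h=0\}$.\\
By (H1), the set $\{|h|\le c\}$ is covered by boundedly many cubes, on each of which some derivative $|\partial_jh|$ is bounded below. On such a cube, we freeze the frequencies other than $\xi_j$ and compute a Hilbert--Schmidt norm in the variable $x_j$. This shows that, if $|F|\le F_*(h)$, then for every ball $B$ of radius $r$,
\begin{equation}\label{eq:agmon}
\|\one_BF(D)\|^2\lesssim r\int_{-c}^cF_*(s)^2ds+\sup_{|s|\ge c}F_*(s)^2.
\end{equation}
From this and the same covering, we get for $r\ge1$ and for every cube $I$ of side $q\le1$,
\begin{equation}\label{eq:shell}
\|\one_B\rho^{-1}\|^2\lessapprox r\delta,\qquad\int_{\R^d}\Theta^2\lessapprox\delta,\qquad\int_I\Theta^2\lessapprox\delta q^{d-1}.
\end{equation}

For $d\ge2$, we need two consequences of curvature. Let $\tilde h:=h/a$, which on bounded sets is $C^3$-close to $\xi\cdot\bar A\xi-\nu$. The function $|q|^{-1}(\tilde h(\cdot+q)-\tilde h)$ is then $C^2$-close to an affine function with gradient $2\bar Aq/|q|$, uniformly for bounded $q$. Its restrictions to the level surfaces of $\tilde h$ near $S$ have uniformly nondegenerate critical points. The part of such a surface where it has modulus at most $s$ thus has measure $O(\sqrt s)$. By the coarea formula,
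\[\big|\{|h|\le s_1\}\cap\{|h(\cdot+q)|\le s_2\}\big|\lesssim s_1(s_2/|q|)^{\frac12}\qquad\text{for }s_1\le s_2\le c.\]
Summing over dyadic $s_1,s_2\ge\delta$, we obtain
\begin{equation}\label{eq:cross}
\sup_{|q|\ge q_0}\int\Theta(\xi)^2\Theta(\xi+q)^2d\xi\lessapprox\delta^{\frac32}q_0^{-\frac12}.
\end{equation}
Next, consider the corridors $\mathcal C_j:=\{x:\dist(x_j,q_0^{-1}\Z)\le2r_0\}$. By uniform convexity of $\tilde h$, the set $\{|h|\le s\}$, for $s\le c$, meets any line within two intervals of length $O(\sqrt s)$. We use a Bloch decomposition in $x_j$ and compute the Hilbert--Schmidt norm on each fiber. This gives
\begin{equation}\label{eq:corr}
\|\one_{\mathcal C_j}\Theta\|^2\lessapprox q_0\sup_\xi\sum_{n\in\Z}\Theta(\xi+2\pi nq_0e_j)^2\lesssim q_0+\sqrt\delta\lesssim q_0.
\end{equation}

\step2 Estimates up to the mean free path.\\
Let $E\subset Q$, let $E^+$ be its $r_0$-neighborhood, and let $F$ be a real symbol with $|F|\le|\Theta|$. We claim that, if $\|\one_{E^+}F\|\le s$ for some $g\le s\le1$, then
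\begin{equation}\label{eq:nck}
\E\big[\|FW_EF\|^t\big]^{\frac1t}\lessapprox\sqrt t\,g\,s\,\|F\|_{\Ld^2}.
\end{equation}
Indeed, cut $E$ into pieces $E_i$ along a grid of side $r_0$. The operators $X_i:=FW_{E_i}F$ form $2^d$ families of independent terms. Since
\[\|FW_{E_i}\|\le\|F\one_{E_i^+}\|_\HS\|W_{E_i}\|\lessapprox g\|F\|_{\Ld^2},\]
we have $X_i^2\lessapprox g^2\|F\|_{\Ld^2}^2F\one_{E_i^+}F$. Moreover, $\Tr[(F\one_{E^+}F)^{t/2}]\le s^{t-2}g^{-C}\le(Cs)^t$. The claim follows from Lemma~\ref{lem:nck}.

In particular, by~\eqref{eq:shell},
\begin{equation}\label{eq:X}
\E[\|X\|^t]^{\frac1t}\lessapprox g^{2-\frac{5\e}8}=g^{\frac{3\e}8}\delta.
\end{equation}
Hence $\|X^\fr\|\le\delta/10$, and $\|X\|\le\delta/10$ outside an event of probability $e^{-t}$, which we discard. Let $G_s$ denote either $(K-is)^{-1}$ or $(K^\fr-is)^{-1}$. Since $|h-i\delta|/\rho^2\ge\delta/\sqrt2$, a Neumann series gives
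\begin{equation}\label{eq:born}
\|\rho G_\delta\rho\|\le2/\delta.
\end{equation}
By~\eqref{eq:shell}, this implies $\delta\|\one_{B_R}G_\delta\|\lessapprox(R\delta)^{1/2}$. For $d=1$ we have $R\delta=g^{\e/2}$, and the proposition is proved.

From now on, let $d\ge2$. From~\eqref{eq:born}, the bound $\|G_\eta\|\le1/\eta$, and the resolvent identity $G_\eta-G_\delta=i(\eta-\delta)G_\eta G_\delta$, we get
\begin{equation}\label{eq:weights}
\|\rho G_\eta\rho\|\lesssim1/\eta,\qquad\|\one_{B_R}G_\eta\rho\|\lesssim1/\delta+\|\one_{B_R}G_\eta\|.
\end{equation}

\step3 Kinetic approximation of the covariance.\\
Let $\Sc(O):=\E[JWJ\,O\,JWJ]$. Let $\mathsf C(x,y,z)$ be the average over $w\in[0,\tau)^d$ of $\E[W(x+w,y+w)W(z+w,w)]$. For $|q|\le1$, define
\[c_q(\xi,\xi'):=\frac{\hat\zeta(\xi+q)\hat\zeta(\xi'+q)\hat\zeta(\xi')\hat\zeta(\xi)}{(2\pi)^d}\iiint\mathsf C(x,y,z)\,e^{-i(\xi+q)\cdot x+i(\xi'+q)\cdot y-i\xi'\cdot z}\,dx\,dy\,dz.\]
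By (H2), $|\mathsf C|\le g^2$ and $\mathsf C$ is supported in a ball of radius $Cr_0$. So $c_q$ and each of its derivatives in $(q,\xi,\xi')$ are $O^*(g^2\langle\xi'\rangle^{-d-1})$. For $q=0$, the integral is the limit of $|E|^{-1}\E|\iint W_E(x,y)e^{-i\xi\cdot x+i\xi'\cdot y}|^2$ along large cubes $E$. Hence $c_0(\xi,\xi')=c_0(\xi',\xi)\ge0$. For bounded $f$, we have
\begin{equation}\label{eq:S}
\Sc\big(e^{iq\cdot x}f(D)\big)=e^{iq\cdot x}\Big(\int c_q(\cdot,\xi')f(\xi')\,d\xi'\Big)(D)+O(g^{20}\|f\|_\infty).
\end{equation}
Indeed, restricting each factor $J$ to frequencies below $1/\tau$ costs $O(g^{20})$. After that, only the zero Fourier mode of the $\tau$-periodic covariance contributes, and the formula is exact.

Let $\varsigma$ be $\pi/|\nabla h|$ times the surface measure on $S$. Define real symbols $\Lambda,\Sigma$ by
\[\Lambda(\xi)+i\Sigma(\xi):=i\eta+\int\frac{c_0(\xi,\xi')}{h(\xi')-i0}\,d\xi',\qquad\text{so that}\quad\Sigma=\eta+\int_Sc_0(\cdot,\xi')\,\varsigma(d\xi').\]
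Then $\Sigma\ge\eta$, and $\Lambda,\Sigma$ and each of their derivatives are $O^*(g^2)$. Set
\[M_\pm:=(h-\Lambda\mp i\Sigma)^{-1},\qquad\Phi_\pm(O):=\Sc(M_\pm OM_\mp).\]
We claim that, in operator norm, for $|q|\le g^2$,
\begin{align}
\Sc(M_\pm)&=\Lambda\pm i(\Sigma-\eta)+O^*(g^4),\label{eq:K1}\\
\Phi_\pm\big(e^{iq\cdot x}f(D)\big)&=e^{iq\cdot x}(\Kc_q^\pm f)(D)+O^*\big(g^2N^2\|f\|_{W^{1,\infty}}\big),\label{eq:K2}
\end{align}
where
\[\Kc^\pm_qf(\xi):=\int_S\frac{c_0(\xi,\xi')f(\xi')}{\Sigma(\xi')\pm\frac i2q\cdot\nabla h(\xi')}\,\varsigma(d\xi').\]
Both claims rely on the following fact: if $|F|+|\nabla F|\le\langle\xi\rangle^{-d-1}$, then
\begin{equation}\label{eq:plemelj}
\int FM_\pm=\int\frac F{h\mp i0}+O^*(g^2).
\end{equation}
Away from $S$ this is clear. Near $S$, let $z:=\Lambda\pm i\Sigma$ and $\partial:=|\nabla h|^{-2}\nabla h\cdot\nabla$. Then $M_\pm=(1-\partial z)^{-1}\partial\log(h-z)$. We integrate by parts, and use that $\log(h-z)-\log(h\mp i0)$ is $O^*(g^2)$ in $\Ld^1(\{|h|\le c\})$. This proves~\eqref{eq:plemelj}, and~\eqref{eq:K1} follows with~\eqref{eq:S}.

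For~\eqref{eq:K2}, we treat the upper sign, the other being identical. Write
\[M_+(\cdot+q)M_-=\frac{M_+(\cdot+q)-M_-}{2id_q},\qquad d_q:=\frac{M_-^{-1}-M_+^{-1}(\cdot+q)}{2i}.\]
We have $\operatorname{Re}d_q\ge\eta$, $|\nabla d_q|\lessapprox g^2$, and $d_q=\Sigma+\frac i2q\cdot\nabla h+O^*(g^4)$. The function $F:=c_q(\xi,\cdot)f/d_q$ thus satisfies $|F|+|\nabla F|\lessapprox N^2\|f\|_{W^{1,\infty}}\langle\cdot\rangle^{-d-1}$. As $\int\langle\cdot\rangle^{-d-1}|M_+|\lessapprox1$, a change of variables shows that $M_+(\cdot+q)$ can be replaced by $M_+$ in the integral against $F$, within the claimed error. By~\eqref{eq:plemelj}, the integral becomes $\int_SF\,d\varsigma$. Replacing $c_q$ by $c_0$ and $d_q$ by $\Sigma+\frac i2q\cdot\nabla h$ costs $O^*(g^2N^2\|f\|_\infty)$, and~\eqref{eq:K2} follows.

Taking $q=0$ and $f=\Sigma$ in~\eqref{eq:K2}, we find in particular
\begin{equation}\label{eq:ward}
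\Sigma-\Phi_\pm(\Sigma)=\eta+O^*(g^4N^2)\ge\tfrac34\eta.
\end{equation}

\step4 Construction of a Lyapunov operator.\\
Let $b:=b_0(\cdot/R)$, where $b_0\ge1$ on $B_1$ and $\hat b_0\in C_c^\infty(B_{1/2})$ is even and nonnegative. Then $b^2=\int e^{iq\cdot x}\mu(dq)$, where $\mu$ has a density between $0$ and $CR^d\one_{B_{1/R}}$. Recall that $1/R\le g^2$. For a family $f=(f_q)_q$ of symbols, set $\Op(f):=\int e^{iq\cdot x}f_q(D)\mu(dq)$. Schur's test in Fourier space gives
\begin{equation}\label{eq:schur}
\|\Op(f)\|\lesssim\sup_\xi\int|f_q(\xi)|\,\mu(dq)+g^2\sup_q\|\nabla f_q\|_\infty.
\end{equation}
The frequencies that are hardly scattered will need a separate argument. To single them out, set
\[\Sigma_0:=N^{\frac14}\eta,\qquad m:=\frac{\Sigma_0}{\Sigma+\Sigma_0},\qquad\mathsf b:=(1-m(D))\,b,\]
and note that $|\nabla m|\lessapprox N$. We claim that, for each sign, there is a self-adjoint $U$ with
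\begin{equation}\label{eq:U}
U-\Phi_\pm(U)=\mathsf b\mathsf b^*+O^*(g^2N^3),\qquad\|U\Sigma^{-1}\|\lessapprox g^\e/\eta.
\end{equation}

Let $s:=(1-m)^2$. On $S$, we solve the linear Boltzmann equation
\begin{equation}\label{eq:boltz}
\big(\Sigma\pm\tfrac i2q\cdot\nabla h\big)\varphi_q=s+\int_Sc_0(\cdot,\xi')\varphi_q(\xi')\,\varsigma(d\xi').
\end{equation}
To do so, we make the collision rate constant by adding fictitious collisions. Let $\Sigma_1:=g^2+\sup\Sigma$, so that $g^2\le\Sigma_1\lessapprox g^2$. Let $(\xi_n)_n$ be the Markov chain on $S$ with transition kernel
\[(\Sigma_1-\eta)^{-1}\big(c_0(\xi,\xi')\varsigma(d\xi')+(\Sigma_1-\Sigma(\xi))\delta_\xi(d\xi')\big),\]
and let $\mathbf E_\xi$ be the expectation for $\xi_0=\xi$. Then~\eqref{eq:boltz} is solved by
\[\varphi_q(\xi):=\frac1{\Sigma_1}\sum_{n\ge0}\Big(1-\frac\eta{\Sigma_1}\Big)^n\,\mathbf E_\xi\bigg[s(\xi_n)\prod_{j=0}^n\Big(1\pm\frac{iq\cdot\nabla h(\xi_j)}{2\Sigma_1}\Big)^{-1}\bigg].\]
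In particular, $|\varphi_q|\le1/\eta$. The one-dimensional marginals of $\mu$ have density $O(R)$. For $n\ge1$, the arithmetic-geometric mean inequality thus gives, along any trajectory,
\[\int\prod_{j=0}^n\Big|1\pm\frac{iq\cdot\nabla h(\xi_j)}{2\Sigma_1}\Big|^{-1}\mu(dq)\lesssim R\Sigma_1\int_\R(1+y^2)^{-\frac{n+1}2}dy\lesssim\frac{R\Sigma_1}{\sqrt n}.\]
Summing over $n$ and using~\eqref{eq:param}, we find
\begin{equation}\label{eq:occ}
\sup_{\xi\in S}\int|\varphi_q(\xi)|\,\mu(dq)\lesssim\Sigma_1^{-1}+R(\Sigma_1/\eta)^{\frac12}\lessapprox g^\e/\eta.
\end{equation}

Let $f_q$ be the right-hand side of~\eqref{eq:boltz}, which is defined on all of $\R^d$. Then $f_q=s+\Kc^\pm_qf_q$ and $\|f_q\|_{W^{1,\infty}}\lessapprox N$. We take $U:=\frac12(\Op(f)+\Op(f)^*)$. Since $\mathsf b\mathsf b^*=\Op(s)+O^*(g^2N)$, the first part of~\eqref{eq:U} follows from~\eqref{eq:K2}. Since $s\le\Sigma/\Sigma_0\le\Sigma g^\e/\eta$, the bound~\eqref{eq:occ} gives $\int|f_q|\mu(dq)\lessapprox\Sigma g^\e/\eta$ everywhere. Moreover, $\Sigma(\cdot+q)\simeq\Sigma$, and the symbols $f_q/\Sigma$ and $f_q/\Sigma(\cdot+q)$ have gradients $O^*(N^2/\eta)$. By~\eqref{eq:schur}, both $\Op(f)\Sigma^{-1}$ and $\Sigma^{-1}\Op(f)$ have norm $O^*(g^\e/\eta)$. This proves~\eqref{eq:U}.

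\step5 Proof that the free model satisfies
\begin{equation}\label{eq:freeest}
\|\one_{B_R}(K^\fr-i\eta)^{-1}\|\lessapprox g^{\e/3}/\eta.
\end{equation}
Let $u\in H^2\otimes\mathcal F$ and $f:=(K^\fr-i\eta)u$. By~\eqref{eq:weights}, $\|u\|\le\|\rho u\|\lesssim\|f\|/\eta$, and also $\|u\|_{H^1}\lesssim\|f\|/\eta$. By~\eqref{eq:fock} and~\eqref{eq:comm}, replacing $u$ by $\chi u$ at most doubles $\|f\|$, and it does not change $\one_{B_R}u$. After this replacement, \eqref{eq:comm} shows that
\[K^\fr u=(h+\cc+\cc^*)u,\qquad\text{where }\cc:=\cc(JWJ)\text{ satisfies }\cc^*O\cc=\Sc(O).\]

\substep{5.1} Factorization.\\
Set $u_\pm:=(M_\pm^{-1}+\cc)u$. By~\eqref{eq:K1},
\[(1+\cc^*M_\pm)u_\pm=\big(M_\pm^{-1}+\cc+\cc^*+\Sc(M_\pm)\big)u=(K^\fr\mp i\eta)u+O^*(g^4\|u\|),\]
and this has norm at most $2\|f\|$. By~\eqref{eq:ward}, $M_\mp\cc$ is a strict contraction for the norm $\|\Sigma^{1/2}\cdot\|$. Given any $w_0$, we can thus solve $(1+M_\mp\cc)w=w_0$, and we get
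\begin{equation}\label{eq:dual}
|\langle w_0,u_\pm\rangle|\le2\|w\|\|f\|.
\end{equation}
For any bounded $O\ge0$ on $\Ld^2(\R^d)$, we have $\langle w,\Phi_\pm(O)w\rangle=\langle w_0-w,O(w_0-w)\rangle$. Hence
\begin{equation}\label{eq:energy}
\langle w,(O-\Phi_\pm(O))w\rangle\le2|\langle w,Ow_0\rangle|.
\end{equation}
For $O=\Sigma$ and $w_0=\Sigma^{-1}y$, this gives $\|w\|\lesssim\|y\|/\eta$. By duality,
\begin{equation}\label{eq:upm}
\|\Sigma^{-1}u_\pm\|\lesssim\|f\|/\eta.
\end{equation}

\substep{5.2} Strongly scattered frequencies.\\
Let $\eta':=g^{-2\e/3}\eta$ and $O:=\Sigma+\eta'U$. The self-adjoint operator $\Sigma^{-1/2}U\Sigma^{-1/2}$ is similar to $U\Sigma^{-1}$, and $\eta'\|U\Sigma^{-1}\|\lessapprox g^{\e/3}$. Hence $O\ge0$. By~\eqref{eq:ward} and~\eqref{eq:U}, we have $O-\Phi_\pm(O)\ge\frac\eta2+\eta'\mathsf b\mathsf b^*$. For $w_0=\Sigma^{-1}\mathsf by$, the estimate~\eqref{eq:energy} becomes
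\[\tfrac\eta2\|w\|^2+\eta'\|\mathsf b^*w\|^2\le2\|\mathsf b^*w\|\|y\|+O^*(g^{\e/3})\|w\|\|y\|.\]
By Young's inequality, $\|w\|\lessapprox g^{\e/3}\|y\|/\eta$. By~\eqref{eq:dual}, this means $\|\mathsf b^*\Sigma^{-1}u_\pm\|\lessapprox g^{\e/3}\|f\|/\eta$. Since $u_--u_+=2i\Sigma u$, we conclude that
\begin{equation}\label{eq:strong}
\|b(1-m)u\|\lessapprox g^{\e/3}\|f\|/\eta.
\end{equation}

\substep{5.3} Weakly scattered frequencies.\\
We write $mu=mM_+u_+-mM_+\cc u$. We have $|mM_+\Sigma|\le\min\{1,\Sigma_0/|h-\Lambda|\}$, and $h-\Lambda$ also satisfies (H1). So~\eqref{eq:agmon} gives $\|\one_{B_R}mM_+\Sigma\|^2\lesssim R\Sigma_0\le g^\e$. With~\eqref{eq:upm}, we get
\begin{equation}\label{eq:weak1}
\|\one_{B_R}mM_+u_+\|\lesssim g^{\e/2}\|f\|/\eta.
\end{equation}
For the other term, we use
\begin{equation}\label{eq:weak2}
\|bmM_+\cc u\|^2=\langle u,\Phi_-(mb^2m)u\rangle\lesssim\|\Phi_-(mb^2m)\rho^{-1}\|\,\|f\|^2/\eta^2.
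\end{equation}
Let $\xi'\in S$. By symmetry, $c_0(\cdot,\xi')$ has norm at most $\Sigma(\xi')$ in $\Ld^1(S,\varsigma)$. Its norm in $C^{2d-2}(S)$ is $O^*(g^2)$. The Gagliardo--Nirenberg inequality on $S$ yields $\sup_Sc_0(\cdot,\xi')\lessapprox(g^2\Sigma(\xi')^2)^{1/3}$. We also have $m^2\Sigma^{2/3}\le\Sigma_0^{2/3}$ and $\min\{1,\dist(\cdot,S)\}\lesssim\sqrt\delta\,\rho$. Hence, for all $\xi\in\R^d$,
\[\rho(\xi)^{-1}c_0(\xi,\xi')m(\xi')^2\lessapprox(g^2\Sigma_0^2)^{\frac13}+g^2\sqrt\delta\lesssim g^2N^{-\frac12}.\]
Now $mb^2m=\Op(m(\cdot+q)m)$, with $m(\cdot+q)\le2m$. By~\eqref{eq:K2} and~\eqref{eq:param},
\[\|\Phi_-(mb^2m)\rho^{-1}\|\lessapprox g^2N^{-\frac12}\sup_{\xi'\in S}\int\frac{\mu(dq)}{\eta+|q\cdot\nabla h(\xi')|}+g^2N^3\lessapprox g^2N^{-\frac12}R=g^\e.\]
Combined with~\eqref{eq:strong}--\eqref{eq:weak2}, this proves~\eqref{eq:freeest}.

\step6 Return to the random model.\\
We shall apply Corollary~\ref{cor:free} after discarding three small parts of $X$.

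\substep{6.1} Truncation.\\
To create independence, let $E:=\{x\in Q:\dist(x_j,q_0^{-1}\Z)>r_0\text{ for all }j\}$. Its connected components $E_i$ have diameter $O(q_0^{-1})$, and the $W_{E_i}$ are independent. By~\eqref{eq:corr} and~\eqref{eq:nck},
\begin{equation}\label{eq:disc}
\E\big[\|\Theta W_{Q\setminus E}\Theta\|^t\big]^{\frac1t}\lessapprox g(t\delta q_0)^{\frac12}=g^{\frac{3\e}8}\eta.
\end{equation}
Next, we remove forward scattering. Cut frequency space into cubes of side $q_0$, with projections $\Pi_j$. Let $\tilde\Pi_j$ be the sum of the projections over the $j$th cube and the cubes that touch it. Set $\Qc(O):=\sum_j\Pi_jO(1-\tilde\Pi_j)$. This map preserves self-adjointness, is an orthogonal projection on Hilbert--Schmidt operators, and satisfies
\[\|O-\Qc(O)\|\le3^d\sup_j\|\tilde\Pi_jO\tilde\Pi_j\|.\]
We apply~\eqref{eq:nck} with $F=\tilde\Pi_j\Theta$, and bound the supremum over $j$ by the $\ell^t$ norm. By~\eqref{eq:shell} and $d\ge2$, the operator $(1-\Qc)(\Theta W_E\Theta)$ then also obeys the bound~\eqref{eq:disc}.

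Finally, we reduce to finite rank. Let $\Pi^\circ$ be the projection on functions that are constant on the cells of a grid of side $g^4$ and vanish on the cells that do not meet $Q^+$. By Poincar\'e's inequality and the decay of $\hat\zeta$, we have $\Theta W_E=\one_{|D|\le1/g}\Theta\Pi^\circ W_E+O(g^4)$. Let $\Pi$ be the projection on the span of the ranges of the operators $\Pi_j\one_{|D|\le1/g}\Theta\Pi^\circ$. It is deterministic and has rank at most $g^{-C}$. Then
\[X':=\sum_i\Pi\,\Qc(\Theta W_{E_i}\Theta)\,\Pi\]
is a sum of independent terms, and it differs from $\Qc(\Theta W_E\Theta)$ by $O(g^4)$. Altogether,
\begin{equation}\label{eq:XX}
\E\big[\|X-X'\|^t\big]^{\frac1t}\lessapprox g^{\frac{3\e}8}\eta.
\end{equation}

\substep{6.2} Parameters of $X'$.\\
By~\eqref{eq:X} and~\eqref{eq:XX}, we have $\sigma(X')\lessapprox g^{2-5\e/8}$. By~\eqref{eq:shell}, we have $\varrho(X')\lessapprox g\delta/q_0$. To estimate $v(X')$, let $\|O\|_\HS\le1$, and let $k$ be the kernel of $\Theta\Qc(\Pi O\Pi)\Theta$. Then $\Tr OX'=\iint k(y,x)W_E(x,y)\,dx\,dy$, and (H2) gives
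\[\E\big[|\Tr OX'|^2\big]\lessapprox g^2\sup_z\int|k(x+z,x)|^2dx.\]
The Fourier kernel of $\Qc(\Pi O\Pi)$ vanishes at $(\xi+q,\xi)$ when $|q|<q_0$. By Plancherel's identity in $x$ and the Cauchy--Schwarz inequality in $\xi$, the last integral is at most a constant times the left-hand side of~\eqref{eq:cross}. Thus $v(X')^2\lessapprox g^2\delta^{3/2}q_0^{-1/2}$. In summary,
\[\sigma(X'/\eta)\lessapprox g^{-\frac15+\frac{3\e}8},\qquad v(X'/\eta)\lessapprox g^{\frac15+\frac\e4},\qquad\varrho(X'/\eta)\lessapprox g^{\frac25},\]
and therefore $\mathcal E_t(X'/\eta)\lessapprox g^{\e/12}$.

\substep{6.3} Conclusion.\\
Define
\[Y:=\big(1+g^{-\e/2}\rho^{-1}\one_{B_R}\rho^{-1}\big)^{-\frac12},\qquad Z:=\eta^{-1}\rho^{-2}(h-i\eta)Y.\]
Then $\|Y\|\le1$, $\|Z\|\lesssim\delta/\eta$, and $\|Y^{-1}\rho u\|^2=\|\rho u\|^2+g^{-\e/2}\|\one_{B_R}u\|^2$. In both the random and the free model,
\[(Z+\eta^{-1}XY)^{-1}=\eta\,Y^{-1}\rho\,G_\eta\rho.\]
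In the free model, this is bounded by a constant, by~\eqref{eq:weights} and~\eqref{eq:freeest}. By~\eqref{eq:fock} and~\eqref{eq:XX}, it remains so when $X^\fr$ is replaced by $(X')^\fr$. Corollary~\ref{cor:free} then bounds $(Z+\eta^{-1}X'Y)^{-1}$. Markov's inequality and~\eqref{eq:XX} allow us to return from $X'$ to $X$. The total probability of failure is at most $g^{-C}e^{-t}\le e^{-t/2}$. On the remaining event,
\[\|\one_{B_R}u\|\lesssim g^{\e/4}\eta^{-1}\|(K-i\eta)u\|\le g^{\e/4}\big(\|u\|+g^{-\frac{11}5}\|Ku\|\big)\]
for all $u\in H^2(\R^d)$. This proves the proposition.\qed

\section{Proof of the spreading of eigenstates and of its limitations}\label{sec:th}

\subsection{Proof of Theorems~\ref{th:main} and~\ref{th:quasi}}
Fix $\lambda$ small. We combine Proposition~\ref{prop:red}, for $\alpha$ close to $\frac d2$, with Proposition~\ref{prop:weak}, for a small exponent $\e'$. Undoing the scaling, we find that, with probability at least $1-C\exp(-\lambda^{-c})$, all $\psi$ in the domain of $H$ satisfy
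\[\|\psi\|_{\Ld^2(B_{R'})}\lesssim g^{\e'/5}\Big(\|\psi\|+g^{2-2\kappa_d}r_\lambda^2\|(H-\lambda)\psi\|\Big),\qquad R':=\tfrac12r_\lambda g^{3\e'/2-\kappa_d}.\]
Since $\beta_d=\frac12+\frac d4\kappa_d$, we have $g^{2-2\kappa_d}r_\lambda^2\lesssim\lambda^{d/2-2\beta_d}$. We also have $R'\ge\lambda^{\e/2-\beta_d}$ if $\frac d2-\alpha$ and $\e'$ are small enough.

We apply this at the energies $\lambda_j:=j^{-1/(d+1)}$. For $\lambda\in[\lambda_{j+1},\lambda_j]$, we have $|\lambda-\lambda_j|\lesssim\lambda^{d+2}\le\lambda^{2\beta_d-d/2}$. The estimate at $\lambda_j$ thus implies the one at $\lambda$, up to a constant, which is absorbed by decreasing $c$. Let $\lambda_\e$ be the largest $\lambda_j$, below a small deterministic threshold, such that the estimate holds at all $\lambda_{j'}$ with $j'\ge j$. A union bound gives $\Pm[\lambda_\e<\lambda]\le C\exp(-\lambda^{-c})$. Decreasing $c$ again, we obtain Theorem~\ref{th:quasi}. Theorem~\ref{th:main} follows, provided that the threshold is chosen so that $\lambda_\e^c<\frac12$.\qed

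\subsection{Proof of Theorem~\ref{th:upper}(i)}
Let $A:=\frac1{2(1+\omega_n)}$ on $[n,n+1)$, where the $\omega_n$ are independent and uniform on $[-\frac12,\frac12]$. We use Pr\"ufer variables and spectral averaging, two classical tools for which we refer to~\cite{PF}.

\step1 Decaying solutions at fixed energy.\\
For a real solution of $-(A\psi')'=\lambda\psi$, set $k:=\sqrt{2\lambda}$ and $(\psi,2A\psi'/k)=\varrho(\sin\vartheta,\cos\vartheta)$. On the $n$th cell,
\[\vartheta'=k(1+\omega_n\cos^2\vartheta),\qquad(\log\varrho)'=\tfrac k2\omega_n\sin2\vartheta.\]
Given $\vartheta(n)=\vartheta$, a Taylor expansion shows that the expectation of $\varrho(n)/\varrho(n+1)$ over $\omega_n$ is $1+k^2\varphi(\vartheta)+O(k^3)$, where
\[\varphi(\vartheta):=\tfrac1{12}\big(\tfrac18\sin^22\vartheta-\tfrac12\cos^2\vartheta\cos2\vartheta\big).\]
The mean of $\varphi$ is $\bar\varphi=-\frac1{192}$. Let $F$ be a periodic primitive of $\bar\varphi-\varphi$. Then the expectation of $(1+kF(\vartheta(n+1)))\varrho(n)/\varrho(n+1)$ is $1+kF(\vartheta)+k^2\bar\varphi+O(k^3)$. By iteration, for $\lambda$ below some $\lambda_0$ and for any initial angle,
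\[\E[\varrho(0)/\varrho(n)]\le2e^{-2c\lambda n}.\]
By reflection, the same bound holds from right to left. Let $\varrho^n$ correspond to the solution with $\vartheta(n)=0$, and set
\[D_+(\lambda):=\liminf_{n\uparrow\infty}\sum_{j=1}^ne^{c\lambda j}\varrho^n(j)/\varrho^n(1).\]
Conditioning on the cells to the right of $j$ and using Fatou's lemma, we get $\E[D_+(\lambda)]\lesssim1/\lambda$. If $D_+(\lambda)$ is finite, compactness provides a nonzero solution with $\varrho(j)\le D_+(\lambda)e^{-c\lambda j}\varrho(1)$ for all $j\ge1$. Define $D_-(\lambda)$ likewise on $(-\infty,0]$. The random set
\[\mathcal Z:=\{\lambda\in(0,\lambda_0):D_+(\lambda)+D_-(\lambda)>\lambda^{-3}\}\]
does not depend on $\omega_0$, and $\Pm[\lambda\in\mathcal Z]\lesssim\lambda^2$.

\step2 Spectral averaging.\\
Let $\mathfrak m$ be the spectral measure of $H$ associated with $\delta_1-\delta_0\in H^{-1}(\R)$. Let $a$ be the value of $A$ on $[0,1)$. For $\im z>0$, set $w:=(H-z)^{-1}(\delta_1-\delta_0)$ and
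\[G(a):=\int\frac{\mathfrak m(d\lambda)}{\lambda-z}=\int_0^1w'.\]
By the Lax--Milgram lemma, $G$ extends analytically to $\im a<0$. Testing the equation with $w$ gives $\im G\ge|\im a||G|^2$ there. So $\im G$ is nonnegative and harmonic, with $\im G(-i)\le1$, and the Poisson formula yields $\int_{1/3}^1\im G(a)\,da\le2\pi$. Letting $\im z\downarrow0$, we see that the average of $\mathfrak m$ over $\omega_0$ has a bounded density. By Step~1, $\int_{\mathcal Z}\lambda^{-2}\mathfrak m(d\lambda)<\infty$ almost surely.

On the other hand, $\int_0^1\lambda^{-2}\mathfrak m(d\lambda)=\infty$. Otherwise, $\delta_1-\delta_0=Hw$ for some $w\in H^1(\R)$. This forces $Aw'=\one_{[0,1]}$, which is incompatible with $w\in\Ld^2(\R)$. As $H$ has no kernel, we conclude that $\mathfrak m((0,\lambda_1)\setminus\mathcal Z)>0$ for all $\lambda_1>0$.

\step3 Conclusion.\\
For $\mathfrak m$-almost every $\lambda$, there is a nonzero polynomially bounded solution $\psi$, see e.g.~\cite{KKS}. If $\lambda\in(0,\lambda_0)\setminus\mathcal Z$, its Wronskians with the two decaying solutions of Step~1 vanish. So $\psi$ is an eigenstate, and $|\psi(x)|\lesssim\lambda^{-3}e^{-c\lambda|x|}\varrho(1)$. Since $\vartheta'\simeq k$, we also have $\|\psi\|_{\Ld^2(0,1)}\gtrsim k\varrho(1)$. Hence $\ell_\theta(\psi)\le C_\theta\lambda^{-1}|\!\log\lambda|$.\qed

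\subsection{Proof of Theorem~\ref{th:upper}(ii)}
The mechanism is the one that produces finitely supported eigenstates in quantum percolation~\cite{KE}. Filonov~\cite{Fil} constructed a bounded, symmetric, uniformly elliptic field $A_*$ on $\R^3$ for which $-\nabla\cdot A_*\nabla$ has a compactly supported eigenfunction $\psi_*$, with eigenvalue $\lambda_*>0$. After rescaling, we may assume that $A_*$ satisfies~\eqref{eq:ell} and that $\psi_*$ is supported in $(0,1)^3$.

For $n\ge1$ and $z\in\{0,\ldots,n-1\}^3$, consider the tile $x\mapsto A_*((z+x)/n)$ on $[0,1)^3$, and give it probability $6\pi^{-2}n^{-5}$. Placing independent tiles on the unit cells of $\Z^3$ defines an admissible field $A$. For $n\ge2$, a given lattice cube of side $n$ carries a copy of $A_*(\cdot/n)$ with probability at least $\exp(-Cn^3\log n)$. By the Borel--Cantelli lemma, almost surely, for all large $n$, such a copy occurs within distance $\exp(C'n^3\log n)$ of the origin. The corresponding translate of $\psi_*(\cdot/n)$ is an eigenstate of $H$ with eigenvalue $\lambda_*/n^2$.\qed

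\begin{thebibliography}{99}
\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Grundlehren Math. Wiss. 352, Springer, 2019.
\bibitem{BCFS} V.~Bach, T.~Chen, J.~Fr\"ohlich, and I.~M.~Sigal. Smooth Feshbach map and operator-theoretic renormalization group methods. \emph{J. Funct. Anal.} 203, 2003.
\bibitem{BBvH} A.~S.~Bandeira, M.~T.~Boedihardjo, and R.~van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.
\bibitem{BDH1} A.~Black, R.~Drogin, and F.~Hern\'andez. Tail bounds for the Dyson series of random Schr\"odinger equations. arXiv:2502.02566.
\bibitem{BDH2} A.~Black, R.~Drogin, and F.~Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468.
\bibitem{Bou02} J.~Bourgain. On random Schr\"odinger operators on $\Z^2$. \emph{Discrete Contin. Dyn. Syst.} 8, 2002.
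\bibitem{Bou18} J.~Bourgain. On a homogenization problem. \emph{J. Stat. Phys.} 172, 2018.
\bibitem{BvH} T.~Brailovskaya and R.~van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34, 2024. arXiv:2201.05142.
\bibitem{BGM} D.~C.~Brydges, G.~Guadagni, and P.~K.~Mitter. Finite range decomposition of Gaussian processes. \emph{J. Stat. Phys.} 115, 2004.
\bibitem{Chen} T.~Chen. Localization lengths and Boltzmann limit for the Anderson model at small disorders in dimension 3. \emph{J. Stat. Phys.} 120, 2005.
\bibitem{DG} M.~Duerinckx and A.~Gloria. Large-scale dispersive estimates for acoustic operators: homogenization meets localization. arXiv:2304.14046.
\bibitem{ESY} L.~Erd\H{o}s, M.~Salmhofer, and H.-T.~Yau. Quantum diffusion of the random Schr\"odinger evolution in the scaling limit. \emph{Acta Math.} 200, 2008.
\bibitem{FK} A.~Figotin and A.~Klein. Localization of classical waves I: Acoustic waves. \emph{Comm. Math. Phys.} 180, 1996.
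\bibitem{Fil} N.~Filonov. Second-order elliptic equation of divergence form having a compactly supported solution. \emph{J. Math. Sci.} 106, 2001.
\bibitem{GO} A.~Gloria and F.~Otto. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.
\bibitem{JSS} S.~John, H.~Sompolinsky, and M.~J.~Stephen. Localization in a disordered elastic medium near two dimensions. \emph{Phys. Rev. B} 27, 1983.
\bibitem{KE} S.~Kirkpatrick and T.~P.~Eggarter. Localized states of a binary alloy. \emph{Phys. Rev. B} 6, 1972.
\bibitem{KKS} A.~Klein, A.~Koines, and M.~Seifert. Generalized eigenfunctions for waves in inhomogeneous media. \emph{J. Funct. Anal.} 190, 2002.
\bibitem{Leh} F.~Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.
\bibitem{LWZ} L.~Li, W.~Wang, and S.~Zhang. Upper and lower bounds for the quantum dynamics of one-dimensional divergence-type random Jacobi operators. arXiv:2601.08796.
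\bibitem{OAI} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three; and Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprints, github.com/openai/math, 2026.
\bibitem{PF} L.~Pastur and A.~Figotin. \emph{Spectra of random and almost-periodic operators}. Springer, 1992.
\bibitem{Pis} G.~Pisier. \emph{Introduction to operator space theory}. Cambridge University Press, 2003.
\bibitem{SSW} W.~Schlag, C.~Shubin, and T.~Wolff. Frequency concentration and location lengths for the Anderson model at small disorders. \emph{J. Anal. Math.} 88, 2002.
\bibitem{SS} R.~Sims and G.~Stolz. Localization in one-dimensional random media: a scattering theoretic approach. \emph{Comm. Math. Phys.} 213, 2000.
\end{thebibliography}

\end{document}
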